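\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[A transition in the Lieb-Robinson velocity]{A transition from positive to zero Lieb-Robinson velocity in a random-field spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a spin-1 chain with a translation-invariant three-site interaction and an i.i.d.\ on-site field of strength $W$. For small $W$ the Lieb-Robinson velocity is strictly positive: a single flipped spin emits a domain wall which almost surely has purely absolutely continuous spectrum and moves ballistically. For large $W$ the wall is localized, and the whole chain obeys a Lieb-Robinson bound with a logarithmic light cone. The wall is a particle on a binary tree in an unbounded, strongly correlated potential. A localization transition in a chain of this kind was recently observed numerically. We prove that both phases exist.
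\end{abstract}

\maketitle

\section{Introduction}

The Lieb-Robinson bound \cite{LR} confines the effect of a local perturbation of a spin system to a linear light cone. The velocity in the bound ignores the on-site terms of the Hamiltonian, so one would like to know how the true velocity responds when these terms are random. Gebert, Moon and Nachtergaele \cite{GMN} showed that strong on-site impurities reduce the prefactor of the bound, and left their effect on the velocity open. Baldwin \cite{Bal} then proved that sufficiently heavy-tailed fields make propagation sub-ballistic. Slow propagation is also known for the random XY chain \cite{HSS} and, in fixed energy intervals, for the XXZ chain \cite{EK}. For general chains at strong disorder, there is a proof of localization under an assumption on level statistics \cite{Imb} and an unconditional proof of anomalous heat conduction \cite{DGHP}.

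All of these results bound propagation from above. The expected picture has a second half: in an interacting chain a weak random field should leave the velocity positive, so that a transition occurs as the field grows. This half is delicate. In the XY chain, for instance, an arbitrarily weak field already makes the velocity zero.

Jobst, Warzel, Altland and Pollmann \cite{JWAP} recently introduced a spin chain whose graph of configurations is exactly a tree. They bounded the spreading of its domain wall rigorously at strong disorder, and found numerical evidence for a transition at finite disorder. We take the idea of such a chain from their work and study a spin-1 realization of it, in a field uniformly distributed in $[-W,W]$. We prove that its Lieb-Robinson velocity satisfies
\begin{equation}\label{eq:intro}
v_{\rm LR}(W)>0\quad\text{for small }W,\qquad\qquad v_{\rm LR}(W)=0\quad\text{for large }W .
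\end{equation}
The precise statement is Corollary \ref{cor:main}. The first half, contained in Theorem \ref{thm:weak}, is our main result.

Delocalization on trees is well understood for weak \emph{independent} potentials \cite{Kl,ASW,FHS,AW12}. Those proofs use the independence of disjoint subtrees, which is absent here: the $2^n$ vertices of depth $n$ share $n$ random variables. Our potential is also not small. Along a branch it performs a random walk, which leaves the band of the free operator however small $W$ is. We do use several ideas from the work on trees. These are the sum rule of Killip and Simon \cite{KS}, applied along paths as by Denisov \cite{Den}, the gain in Jensen's inequality \cite{ASW}, convex functions of the Green function \cite{FHS}, and the derivation of ballistic motion from current conservation \cite{AW12}. Independence of subtrees is replaced by a dephasing mechanism, described after Corollary \ref{cor:main}.

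\section{Preliminaries and notation}\label{sec:prelim}

Each site $x\in\mathbb Z$ carries a spin 1, with basis $|+\rangle,|0\rangle,|-\rangle$. The spin matrices $S^1$ and $S^3$ act by
\[
S^3|\pm\rangle=\pm|\pm\rangle,\quad S^3|0\rangle=0,\quad S^1|\pm\rangle=\tfrac1{\sqrt2}|0\rangle,\quad S^1|0\rangle=\tfrac1{\sqrt2}\big(|+\rangle+|-\rangle\big).
\]
We call a site \emph{empty} if it is in the state $|0\rangle$. The projection $Q_x=(S^3_x)^2$ detects an occupied site. The Hamiltonian on $[-L,L]$ is
\begin{equation}\label{eq:H}
H_L=\sum_{|x|<L}\Phi_x+\sum_{|x|\le L}h_xS^3_x,\qquad \Phi_x=Q_{x-1}\,S^1_x\,(1-Q_{x+1}),
\end{equation}
where the $h_x$ are independent and uniformly distributed in $[-W,W]$. Set $\tau^L_t(A)=e^{itH_L}Ae^{-itH_L}$. This dynamics satisfies a Lieb-Robinson bound which does not depend on the fields, and it has a thermodynamic limit $\tau_t$ \cite{NSY}. We write $S_A$ for the smallest interval supporting a local observable $A$.

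We define $v_{\rm LR}(W)$ as the infimum of all $v>0$ for which there are $C,\mu>0$ such that
\begin{equation}\label{eq:vLR}
\E\,\|[\tau_t(A),B]\|\le C\|A\|\|B\|\,e^{-\mu(d(S_A,S_B)-v|t|)}
\end{equation}
for all single-site observables $A,B$ and all $t\in\R$.

The state $\Omega$ with all sites empty is stationary. Consider the binary tree of finite words $v=(v_1,\dots,v_{|v|})$ in the letters $\pm1$, whose root $o$ is the empty word. To $v$ we associate the product state with $|+\rangle$ at site $0$, with $|v_j\rangle$ at site $j$ for $1\le j\le|v|$, and with all other sites empty. It has a domain wall at position $|v|$. These states span an invariant subspace. Up to the constant $h_0$, the Hamiltonian acts on it as
\begin{equation}\label{eq:tree}
\sH=\sT+\sV,\qquad \sV(v)=\sum_{j=1}^{|v|}v_jh_j ,
\end{equation}
where $\sqrt2\,\sT$ is the adjacency operator of the tree. Note that $\|\sT\|=2$. The probability that a wall started at the origin is within distance $R$ at time $t$ is
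\[
P_t(R)=\sum_{|v|\le R}|\langle\delta_v,e^{-it\sH}\delta_o\rangle|^2 .
\]

\section{Main results}

Our main theorem states that at weak disorder the total time which the wall spends within distance $R$ is at most linear in $R$.

\begin{theorem}\label{thm:weak}
There is $W_0>0$ such that the following holds for $0<W\le W_0$.
\begin{enumerate}
\item[(i)] Almost surely, the spectrum of $\sH$ is purely absolutely continuous.
\item[(ii)] There is a non-random $v_W>0$ such that, almost surely,
\begin{equation}\label{eq:ballistic}
\limsup_{R\to\infty}\frac1R\int_0^\infty P_t(R)\,dt\le\frac1{v_W}.
\end{equation}
The same bound holds with $P_t(R)$ replaced by $\E P_t(R)$.
\end{enumerate}
\end{theorem}

In particular $\limsup_{T\to\infty}T^{-1}\int_0^TP_t(vT)\,dt\le v/v_W$ for every $v>0$. So the whole wave function moves ballistically, and not merely a part of it.

At strong disorder we have the opposite behavior. Part (i) of the next theorem is an estimate in operator norm, with no restriction on the energy or on the number of walls. Part (ii) is of the same type as the rigorous result of \cite{JWAP}.

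\begin{theorem}\label{thm:strong}
There are $W_1,C,\mu>0$ such that the following holds for $W\ge W_1$.
\begin{enumerate}
\item[(i)] For all $L$, all $t\in\R$ and all $A,B$ supported in $[-L,L]$ with $S_A\cap S_B=\emptyset$,
\[
\E\,\|[\tau_t^L(A),B]\|\le C\|A\|\|B\|\,|t|\,e^{-\mu d(S_A,S_B)} .
\]
The same bound holds for $\tau_t$.
\item[(ii)] Almost surely $\sH$ has pure point spectrum, and $\E\sup_t(1-P_t(R))^{1/2}\le4^{-R}$ for all $R\in\mathbb N$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
We have $v_{\rm LR}(W)\ge v_W>0$ for $0<W\le W_0$, and $v_{\rm LR}(W)=0$ for $W\ge W_1$.
\end{corollary}

\begin{proof}
The second claim follows from Theorem \ref{thm:strong}(i). For the first, let $A=|+\rangle\langle0|+|0\rangle\langle+|$ at site $0$ and $B=Q_{R+1}$. Since $\tau_t(B)\Omega=0$,
\[
\|[\tau_{-t}(A),B]\|^2\ge\|\tau_t(B)A\Omega\|^2=1-P_t(R).
\]
If \eqref{eq:vLR} holds and $v'>v$, then $\E P_t(R)\to1$ as $R\to\infty$, uniformly in $0\le t\le R/v'$. Theorem \ref{thm:weak}(ii) then gives $v'\ge v_W$.
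\end{proof}

We do not treat the range $W_0<W<W_1$, and we do not show that there is a single critical value. The chain \eqref{eq:H} is kinetically constrained, and the proof uses this. The corresponding question for the random-field Heisenberg chain is not settled here.

The mechanism behind Theorem \ref{thm:weak} is the following. When the wall advances, it splits into two branches whose kinetic energies differ by $2h_x$. If it were trapped, the Green function would have narrow resonances and the two branches would respond very differently. This produces a gain in Jensen's inequality which exceeds the loss allowed by the sum rule (Section \ref{ss:entropy}). A convex function of the Green function upgrades this logarithmic estimate to high moments (Section \ref{ss:moments}). The same estimates then show that waves returning from far away cancel (Section \ref{ss:memory}), which gives a bound uniform in the energy.

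\section{Proofs}

Throughout, $C$ and $c$ denote positive absolute constants, while $C_W$ and $c_W$ may depend on $W$.

\subsection{Auxiliary results}\label{ss:aux}

Let $\sH_x$ be the operator \eqref{eq:tree} with the fields $h_{x+1},h_{x+2},\dots$. Let $\mu_x$ be its spectral measure for $\delta_o$, and let $g_x(z)=\int(s-z)^{-1}d\mu_x(s)$. The measure $\mu_x$ has second moment $1$. It is even, because the map $\delta_v\mapsto(-1)^{|v|}\delta_{-v}$ conjugates $\sH_x$ to $-\sH_x$. The function $g_x$ is measurable with respect to $\cF_x=\sigma(h_j:j>x)$. We write $\E_x=\E[\,\cdot\mid\cF_x]$ and refer to $x$ as a \emph{level}.

For a sequence of functions $(f_x)$, set
\[
\tilde f_x(z)=\tfrac12f_{x+1}(z+h_{x+1})+\tfrac12f_{x+1}(z-h_{x+1}).
\]
The Schur complement formula gives
\begin{equation}\label{eq:rec}
g_x(z)=\frac{-1}{z+\tilde g_x(z)},\qquad
G(v):=\langle\delta_v,(\sH-z)^{-1}\delta_o\rangle=(-\sqrt2)^{-|v|}\prod_{j=0}^{|v|}g_j\big(z-\sV(v_1,\dots,v_j)\big).
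\end{equation}
The analogue of $g_x$ for zero field is denoted by $\gamma$. It solves $\gamma=-1/(z+\gamma)$ and extends continuously to $\R$. There $|\gamma|=1$ on $[-2,2]$, and $|\gamma(E)|^{-1}=|E|/2+\sqrt{E^2/4-1}$ otherwise.

The Stieltjes transform $f$ of any probability measure obeys the weak $L^1$ bound
\begin{equation}\label{eq:weak}
|\{E:|f(E+i\eta)|>s\}|\le C/s\qquad(\eta\ge0,\ s>0);
\end{equation}
see \cite{AWbook}. Applying this to $g_x$ and to $\tilde g_x$, we get
\begin{equation}\label{eq:log}
\int_{-4}^4\big|\log|g_x(E+i\eta)|\big|\,dE\le C\qquad(0<\eta\le1).
\end{equation}

\begin{lemma}\label{lem:peel}
If every $\mu_x$ is absolutely continuous, then $\sH$ has purely absolutely continuous spectrum. If every $\mu_x$ is pure point, then $\sH$ has pure point spectrum.
\end{lemma}

\begin{proof}
In the first case let $\varphi$ lie in the singular subspace of $\sH$. This subspace is invariant and orthogonal to $\delta_o$, so $e^{-it\sH}\varphi$ vanishes at the root for all $t$. Its restrictions to the two subtrees therefore evolve under $\sH_1\pm h_1$. Their spectral measures add up to that of $\varphi$, so they are singular as well. By induction $\varphi$ vanishes at every depth. In the second case, argue in the same way with the continuous subspace.
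\end{proof}

\subsection{An entropy inequality}\label{ss:entropy}

In Sections \ref{ss:entropy}--\ref{ss:weak}, $W$ is smaller than a suitable absolute constant and $0<\eta\le\eta_0(W)\le W^2$. We set $\ell=\log(1/\eta)$ and abbreviate $g_x(E+i\eta)$ to $g_x(E)$. By \eqref{eq:rec}, the function $\rho_x=\im g_x$ satisfies
\begin{equation}\label{eq:rho}
\rho_x=|g_x|^2(\eta+\tilde\rho_x),\qquad \int_\R\rho_x\,dE=\pi .
\end{equation}

We will need some estimates for more general functions. A \emph{minorant} is a family $(r_x)$, defined for all levels up to some top level, of continuous $\cF_x$-measurable functions with
\[
\eta|g_x|^2\le r_x\le\rho_x,\qquad r_x\ge|g_x|^2\,\tilde r_x ,
\]
the last condition being imposed below the top level. The basic example is $r_x=\rho_x$. Given a minorant, put $u_x=\log r_x$, $u_x^-=\max(-u_x,0)$ and $\phi(s)=\log\cosh(s/2)$. Define
\begin{gather*}
Z_x=\int_{-1}^1u_x^-\,dE,\qquad \bar Z_x=\int_{-3}^3u_x^-\,dE,\\
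\cG_x=\int_{-3/2}^{3/2}\phi\big(u_x(E+h_x)-u_x(E-h_x)\big)dE,\qquad
D_x=\sup_{|s|\le W}\int_{-7/5}^{7/5}\phi\big(u_x(E+s)-u_x(E)\big)dE .
\end{gather*}
By \eqref{eq:log} we always have $\bar Z_x\le C\ell$. We will use the inequalities $\phi(s+s')\le2\phi(s)+2\phi(s')$ and $|s|\le2\phi(s)+2$.

\begin{lemma}\label{lem:entropy}
For every minorant and every $n\ge0$,
\[
Z_x+\sum_{j=x+1}^{x+n}\cG_j\le C\,(1+Wn+\bar Z_{x+n}).
\]
\end{lemma}

\begin{proof}
Fix the fields. We introduce an auxiliary Markov chain with $Y_x=0$, and denote its expectation by $\mathbf E$. Writing $h=h_{j+1}$, it moves to $Y_{j+1}=Y_j\pm h$ with probability $(1\pm b)/2$, where
\[
b=-Y_jh/W\ \text{ if }|Y_j|\le\tfrac14,\qquad b=-\sgn(Y_jh)\ \text{ otherwise.}
\]
Then $|Y_j|\le1/2$ and $\mathbf E[Y_{j+1}^2\mid Y_j]\le(1-2h^2/W)Y_j^2+h^2$. Hence $\mathbf EY_j^2\le W/2$ for all $j$.

With $u_\pm=u_{j+1}(E\pm h)$ and $s=u_+-u_-$ we have
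\[
\log\tilde r_j(E)=\tfrac{1+b}2u_++\tfrac{1-b}2u_-+\phi(s)-\tfrac12bs .
\]
If $|Y_j|\le1/4$, then $|b|\le|Y_j|$ and $\phi(s)-bs/2\ge\phi(s)/2-CY_j^2$. Otherwise $\phi(s)-bs/2\ge-\log2\ge-CY_j^2$.

Let $w(E)=(2\pi)^{-1}\sqrt{(4-E^2)_+}$ and $\zeta_j=\mathbf E\int w(E-Y_j)u_j(E)\,dE$. We integrate the inequality $u_j\ge\log|g_j|^2+\log\tilde r_j$ against $w(E-Y_j)$ and apply the sum rule, Lemma \ref{lem:sumrule}. Since $|Y_j|\le1/4$ with probability at least $1/2$, this gives
\[
\zeta_j\ge\zeta_{j+1}-CW+c\,\cG_{j+1}.
\]
Finally $\zeta_{x+n}\ge-\bar Z_{x+n}$, and $\zeta_x\le C-cZ_x$ because $u_x\le\rho_x$.
\end{proof}

To reach energies near the edges of the band, we follow a single branch of the tree. For either sign,
\begin{equation}\label{eq:branch}
u_j^-(E)\le u_{j+1}^-(E\pm h_{j+1})+\log2+2\big|\log|g_j(E)|\big| .
\end{equation}
Let $\nu(x)$ be the least $n$ such that $|h_{x+1}|+\dots+|h_{x+n}|\ge5$. The formula for the volume of a simplex gives
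\begin{equation}\label{eq:nu}
\mathbb P(\nu(x)>n)\le p_n:=(5/W)^n/n!\,.
\end{equation}

\begin{lemma}\label{lem:transport}
Let $n\ge\nu(x)$. For every minorant and every interval $J\subset[-3,3]$ with $W\le|J|\le1/2$,
\[
\int_Ju_x^-\,dE\le C|J|\,Z_{x+n}+Cn .
\]
In particular $\bar Z_x\le C(Z_{x+n}+n)$.
\end{lemma}

\begin{proof}
There is an interval $J'\subset[-1,1]$ of length $|J|+2W$ with $\int_{J'}u^-_{x+n}\le C|J|Z_{x+n}$. Translate $J$ successively by $\pm h_{x+1},\dots,\pm h_{x+n}$, each time moving its center towards that of $J'$. All translates lie in $[-4,4]$, and the last one lies in $J'$. Now integrate \eqref{eq:branch} and use \eqref{eq:log}.
\end{proof}

\begin{lemma}\label{lem:rough}
For every minorant:
\begin{enumerate}
\item[(a)] $\mathbb P(\cG_x\ge D_x/4\mid\cF_x)\ge1/4$;
\item[(b)] $|S|\,Z_x\le2\int_Su_x^-\,dE+C(1+D_x)/W$ for every measurable $S\subset[-1,1]$.
\end{enumerate}
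\end{lemma}

\begin{proof}
(a) Write $\cG(h)$ for $\cG_x$ as a function of $h_x$; the function $u_x$ does not depend on $h_x$. Let $s$ attain the supremum in $D_x$. For $|h|\le W/2$ and $h'=h-s/2$, we have
\[
u_x(E+s)-u_x(E)=[u_x(E+s)-u_x(E+s-2h)]-[u_x(E)-u_x(E-2h')].
\]
Hence $D_x\le2\cG(h)+2\cG(h')$. So $\cG\ge D_x/4$ on a subset of $[-W,W]$ of measure at least $W/2$.

(b) Dividing $[E,E']$ into $\lceil2/W\rceil$ equal steps gives
\[
\iint_{[-1,1]^2}|u_x(E)-u_x(E')|\,dE\,dE'\le C(1+D_x)/W.
\]
Now integrate $u_x^-(E)\le u_x^-(E')+|u_x(E)-u_x(E')|$ over $[-1,1]\times S$.
\end{proof}

The next lemma says that $\rho_x$ cannot be both small and slowly varying.

\begin{lemma}\label{lem:smooth}
Let $r=\rho$, fix $N\ge1$, and let $W$ be small enough in terms of $N$. There is $a_W\ge1$, depending only on $W$ and $N$, such that $\max(D_x,D_{x+1})\le NW$ implies $Z_x\le a_W$.
\end{lemma}

\begin{proof}
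Let $b$ be an absolute integer constant, to be fixed below. Put
\[
f=\log|g_x|=\tfrac12\big(u_x-\log(\eta+\tilde\rho_x)\big).
\]
An increment of $\log(\eta+\tilde\rho_x)$ is bounded in modulus by the sum of the moduli of the corresponding increments of $u_{x+1}(\cdot\pm h_{x+1})$. Hence $\int_{-5/4}^{5/4}\phi(f(E+s)-f(E))dE\le CNW$ for $|s|\le W$. Dividing longer increments into $2b$ steps, we see that the set
\[
\mathcal S=\big\{(E,E')\in[-1,1]^2:\ |E-E'|\le2bW,\ |f(E)-f(E')|\ge1\big\}
\]
has area at most $C_bNW^2$.

Fix $k\ge bC_bN$ disjoint closed intervals in $[-1/2,1/2]$. As $W\to0$ we have $g_x\to\gamma$ locally uniformly in the upper half-plane, and uniformly in the fields. This follows from the resolvent identity and $|\sV(v)|\le W|v|$. The bounded functions $E\mapsto\arg g_x(E+i\eta+iW)$ therefore converge weakly to $\arg\gamma$. On $[-1/2,1/2]$ the limit is $\arccos(-E/2)\in(\pi/4,3\pi/4)$. So for small $W$, each of the $k$ intervals contains a point $E_*$ at which
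\begin{equation}\label{eq:sector}
\arg g_x(E_*+i\eta+iW)\in[\pi/4,3\pi/4].
\end{equation}
The windows $J=[E_*-bW,E_*+bW]$ around these points are disjoint. For one of them, $\mathcal S\cap J^2$ has area at most $W^2/b$. Fix this window.

Let $\mathsf P$ be the Poisson measure of the point $E_*+iW$. Its density is at most $1/W$, and $\mathsf P(J^c)\le1/b$. Thus $|f(E)-f(E')|\ge1$ has $\mathsf P\otimes\mathsf P$-probability at most $3/b$. Hence there is $f_0\in\R$ with $\mathsf P(|f-f_0|\ge1)\le3/b$.

Let $\omega(\zeta)$ be the harmonic measure of $\{t\in\R:|\log|t|-f_0|\ge2\}$ seen from a point $\zeta$ of the upper half-plane. By scale invariance, $\omega\ge c_0$ on the sector in \eqref{eq:sector}, with an absolute $c_0>0$. Also $\omega(\zeta)\le C\im\zeta/|\zeta|$ when $|\log|\zeta|-f_0|\le1$. Since $\omega\circ g_x$ is bounded and harmonic,
\[
c_0\le\int\omega(g_x(E))\,d\mathsf P(E)\le\frac4b+\frac CW\int_J\frac{\rho_x}{|g_x|}\,dE .
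\]
Choose $b\ge8/c_0$. As $\rho_x\le|g_x|$, we conclude that $\rho_x\ge c|g_x|$ on a subset of $J$ of measure at least $cW$. By \eqref{eq:log}, the integral of $u_x^-$ over this set is at most $C$. Now apply Lemma \ref{lem:rough}(b).
\end{proof}

\begin{proposition}\label{prop:exp}
Let $r=\rho$. There is an absolute $c_1>0$ such that $\E_{x+n}\,e^{c_1Z_x/W}\le C_W$ whenever $n\ge\ell^2/4$.
\end{proposition}

\begin{proof}
Take $x=0$, and let $N$ be an absolute constant, to be fixed below. Call a level $j$ \emph{good} if $Z_j\le a_W$, and \emph{rough} if $D_j>NW$. By Lemma \ref{lem:smooth}, if $j$ is not good then $j$ or $j+1$ is rough.

Put $\nu=\nu(0)$. The event $\nu>n$ contributes at most $e^{C\ell/W}p_n\le1$, so suppose that $\nu\le n$. Let $j_*$ be the first good level in $[\nu,n]$, or $j_*=n$ if there is none. Let $m\ge0$ be the largest level with $|h_{m+1}|+\dots+|h_{j_*}|\ge5$, and put $k=j_*-m$. Since $Z_n\le C\ell\le Wn$, in either case $Z_{j_*}\le a_W+W(m+k)$. Lemmas \ref{lem:entropy} and \ref{lem:transport} give
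\[
Z_0+\sum_{j=1}^m\cG_j\le C_1(a_W+k+Wm),
\]
with $C_1$ independent of $N$. Moreover, at least $(m-\nu)/2$ of the levels $1,\dots,m$ are rough.

Put $\lambda=1/(NW)$. By Lemma \ref{lem:rough}(a), a rough level has $\E_je^{-\lambda\cG_j}\le\frac34+\frac14e^{-1/4}=:e^{-c_2}$. Integrating out $h_1,h_2,\dots$ in this order, we find that
\[
\mathcal M_i=\prod_{j=1}^i\exp\big(-\lambda\cG_j+c_2\mathbf 1\{j\text{ is rough}\}\big)
\]
satisfies $\E_n\mathcal M_i\le1$ for each $i\le n$. With the choice $N=\max(1,4C_1/c_2)$,
\[
e^{\lambda Z_0}\le\exp\big(\lambda C_1(a_W+k)+\tfrac12c_2\nu-\tfrac14c_2m\big)\,\mathcal M_m .
\]
By \eqref{eq:nu}, any given value of $(m,k,\nu)$ has probability at most $(p_{k-1}p_{\nu-1})^{1/2}$. Take square roots in the last display, sum over these values and apply the Cauchy-Schwarz inequality. The sum converges because $p_k$ decays faster than exponentially. This proves the claim with $c_1=1/(2N)$.
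\end{proof}

\subsection{Moment bounds}\label{ss:moments}

Fix $\alpha=10^{-3}$, $\beta=10^{-5}$ and $p=400$. Let $\kappa(E)=\min\{\alpha,(2+2\alpha-|E|)_+\}$. For a minorant, define
\[
\psi_x=\big(|g_x-\gamma|-\beta\big)_++\kappa,\qquad U_x=\frac{\psi_x^2}{r_x},
\]
where $\gamma=\gamma(E)$ is evaluated on the real axis. Thus $U_x$ controls $1/r_x$ on a neighborhood of the band, while further out it only detects resonances.

We have $\psi_x=0$ for $|E|>C/\eta$. For $|E|\le C/\eta$ we have $|g_x|\ge c\eta$, hence $r_x\ge c\eta^3$ and $U_x\le C\eta^{-3}$. This gives the crude bound
\begin{equation}\label{eq:crude}
\int_\R U_x^p\,dE\le\eta^{-4p}.
\end{equation}
Let $\Theta_x$ be the largest average of $\log^+U_x$ over an interval of length $4W$ in $[-3,3]$. Since $\psi_x\le|g_x|+2$, we get from \eqref{eq:log} and Lemma \ref{lem:transport} that
\begin{equation}\label{eq:Theta}
\Theta_x\le C\ell/W,\qquad\qquad\Theta_x\le CZ_{x+n}+Cn/W\quad\text{if }n\ge\nu(x).
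\end{equation}

\begin{lemma}\label{lem:drift}
For every minorant,
\[
\E_{x+1}\int_\R U_x^p\,dE\le\frac12\int_\R U_{x+1}^p\,dE+Ce^{C\Theta_{x+1}} .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:convex}
U_x\le\tfrac54\,\tilde U_x\ \text{ on }\R,\qquad U_x\le0.97\,\tilde U_x\ \text{ for }|E|\ge2+2\alpha .
\end{equation}
Fix $E$ and write $h=h_{x+1}$. Put $\Sigma=i\eta+\tilde g_x(E)$ and $d=|\Sigma-\gamma(E)|$. Let $t$ be the average of $(|g_{x+1}-\gamma|-\beta)_+$ over the two points $E\pm h$. Since $\gamma$ is uniformly continuous, $d\le t+1.01\beta$.

From $g_x=-1/(E+\Sigma)$ and $\gamma=-1/(E+\gamma)$ we obtain $|g_x-\gamma|=|g_x||\gamma|d$ and $\big||g_x|^{-1}-|\gamma|^{-1}\big|\le d$. Hence
\[
\frac{|g_x-\gamma|-\beta}{|g_x|}\le(|\gamma|+\beta)d-\beta .
\]
For $|E|\ge2+\alpha$ we have $|\gamma|\le0.97$, and the right side is at most $0.98t$. For $|E|\le2+\alpha$ it is at most $1.01t+0.01\kappa$. On the support of $\kappa$ we have $|\gamma|^{-1}\le1.046$, so that
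\[
\kappa/|g_x|\le\kappa(1.046+d)\le1.05\kappa+0.001t.
\]
Finally, $\kappa(E)$ is at most $1.01$ times the average of $\kappa(E\pm h)$. For $|E|\ge2+\alpha+W$ this follows from convexity. Otherwise it holds because $\kappa$ is $1$-Lipschitz and $\kappa(E)\ge\alpha-W$.

Altogether $\psi_x/|g_x|\le1.1\,\tilde\psi_x$, and the factor is $0.98$ for $|E|\ge2+2\alpha$. Now \eqref{eq:convex} follows from $r_x\ge|g_x|^2\tilde r_x$ and the Cauchy-Schwarz inequality $\tilde\psi_x^2/\tilde r_x\le\tilde U_x$.

Put $b_\pm=U_{x+1}(E\pm h)$. If one of these numbers is less than a fifth of the other, \eqref{eq:convex} gives $U_x(E)\le\frac34\max b_\pm$. In all cases, therefore,
\[
U_x(E)^p\le\sum_\pm b_\pm^p\Big(0.97^p+(5/4)^p\,\mathbf 1\{|E|\le5/2,\ b_\mp\ge b_\pm/5\}\Big).
\]
Integrate over $E$, substitute $E'=E\pm h$, and average over $h$. The other point $E'\mp2h$ is uniformly distributed in $[E'-2W,E'+2W]$. Put $\delta=\frac18(4/5)^p$. By Markov's inequality for $\log^+U_{x+1}$, the indicator has expectation at most $\delta$ whenever $U_{x+1}(E')>5e^{\Theta_{x+1}/\delta}$. It vanishes if $|E'|>3$. Since $2\cdot0.97^p+2(5/4)^p\delta\le1/2$, the lemma follows.
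\end{proof}

\begin{proposition}\label{prop:moment}
Let $r=\rho$ and $n=\lceil\ell^2\rceil$. Then $\E_{x+n}\int_\R U_x^p\,dE\le C_W$.
\end{proposition}

\begin{proof}
Let $x\le j\le x+n/2$. For $k\le n/4$, the event $\nu(j)=k$ is independent of $\cF_{j+k}$. On this event we use the second bound in \eqref{eq:Theta} and Proposition \ref{prop:exp} at level $j+k$, which applies once $c_1/W$ exceeds an absolute constant. On the event $\nu(j)>n/4$ we use the first bound in \eqref{eq:Theta}. Together with \eqref{eq:nu}, this gives $\E_{x+n}e^{C\Theta_j}\le C_W$. Now iterate Lemma \ref{lem:drift} $\lfloor n/2\rfloor$ times, starting from \eqref{eq:crude}.
\end{proof}

For $r=\rho$ we have $1/\rho_x\le U_x/\alpha^2$ when $|E|\le2+\alpha$, and $\rho_x\le4U_x$ when $\rho_x\ge4$. Hence
\begin{equation}\label{eq:conseq}
\int_{|E|\le2+\alpha}\rho_x^{-p}\,dE+\int_\R(\rho_x^2+\rho_x^4)\,dE\le C+C\int_\R U_x^p\,dE .
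\end{equation}

\subsection{Loss of memory}\label{ss:memory}

The moment bound still allows $\rho_x$ to be very small on very short intervals of energies. To exclude this we estimate the derivative of $g_0$. Differentiating \eqref{eq:rec} gives $g_x'=g_x^2(1+\tilde g'_x)$. Let $K=\lceil\eta^{-1/4}\rceil$, and define analytic functions on the upper half-plane by
\[
\Delta_K=g_K',\qquad\Delta_x=g_x^2\,\tilde\Delta_x\quad(x<K).
\]
Then
\begin{equation}\label{eq:derivative}
g_0'=\sum_{|v|<K}G(v)^2+\Delta_0 .
\end{equation}
For $\im z=s$ we have $|g'_K|\le\im g_K/s$ and $\im g_x\le1/s$. By \eqref{eq:rho} at height $s$, it follows that
\begin{equation}\label{eq:inside}
|\Delta_x(z)|\le s^{-1}(1+s^2)^{-(K-x)}\im g_x(z)\le s^{-2}(1+s^2)^{-(K-x)} .
\end{equation}
At height $\eta$, put $M_x=\sup_E|\Delta_x(E)|/\rho_x(E)$. Again by \eqref{eq:rho}, $M_x\le M_{x+1}\le1/\eta$.

\begin{proposition}\label{prop:memory}
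We have $\E M_0^2\le2$.
\end{proposition}

\begin{proof}
Put $n=\lceil\ell^2\rceil$ and $\theta=\eta^{1/20}$. We claim that, for $x+2n\le K$,
\begin{equation}\label{eq:block}
\mathbb P\Big(M_x\le\eta\ \text{ or }\ M_x\le(1-\theta/2)M_{x+2n}\ \Big|\ \cF_{x+2n}\Big)\ge c_W .
\end{equation}
Iterating this gives $\E M_0\le\eta+\eta^{-1}(1-c_W\theta/2)^{\lfloor K/2n\rfloor}\le2\eta$. The proposition follows, since $M_0\le1/\eta$.

To prove \eqref{eq:block}, let $x_0=x+n$. By Proposition \ref{prop:moment} and \eqref{eq:conseq}, with conditional probability at least $1/2$ we have
\begin{equation}\label{eq:typical}
\int_\R(\rho_{x_0}^2+\rho_{x_0}^4)\,dE\le C_W,\qquad\int_0^W\rho_{x_0}\,dE\ge c_W .
\end{equation}
Condition on $\cF_{x_0}$, and suppose that \eqref{eq:typical} holds and that $M:=M_{x_0}>\eta$. The functions
\[
r_j=\rho_j-|\Delta_j|/M\qquad(j\le x_0-1)
\]
form a minorant, by \eqref{eq:rho}. For the rest of the proof, $u_j,Z_j,\cG_j,D_j,U_j$ and $\Theta_j$ refer to this minorant. We will show that $r_j\ge\theta\rho_j/2$ everywhere, at some level $j\ge x$, with probability at least $c_W$.

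\medskip\noindent\emph{Step 1: cancellation on a set of positive measure.}
The functions $\Delta_{x_0}(\cdot+i\eta)/M$ are bounded in $L^2(\R)$ by \eqref{eq:typical}. By \eqref{eq:inside}, their Poisson integrals tend to zero as $\eta\to0$, uniformly in the fields. So they tend weakly to zero, and $\int_0^W\Delta_{x_0}\,dE/M\to0$.

Let $\rho_\pm$ and $\Delta_\pm$ be the values of $\rho_{x_0}$ and $\Delta_{x_0}$ at $E\pm h$, where $h=h_{x_0}$. Put
\[
\sigma(E,h)=\tfrac12(\rho_++\rho_-)-\tfrac12|\Delta_++\Delta_-|/M\ge0 .
\]
Then $r_{x_0-1}\ge|g_{x_0-1}|^2\sigma$, and
\[
(\rho_++\rho_-)\,\sigma\ge\tfrac14\big((\rho_++\rho_-)^2-|\Delta_++\Delta_-|^2/M^2\big)\ge\tfrac12\big(\rho_+\rho_--\re\Delta_+\overline{\Delta_-}/M^2\big).
\]
Integrate this over $(E+h,E-h)\in[0,W]^2$. The right side gives
\[
\tfrac12\Big(\int_0^W\rho_{x_0}\Big)^2-\tfrac12\Big|\int_0^W\Delta_{x_0}/M\Big|^2\ge c_W .
\]
Since $\sigma\le\rho_++\rho_-$ and $\rho_{x_0}$ is bounded in $L^4$, we have $\sigma\ge c_W$ on a set of $(E,h)$ of area at least $c_W$. Using \eqref{eq:log}, we conclude that with probability at least $c_W$ there is a set $S\subset[0,W]$ with
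\[
|S|\ge c_W,\qquad\int_Su_{x_0-1}^-\,dE\le C_W .
\]
Condition on such a value of $h_{x_0}$.

\medskip\noindent\emph{Step 2: from this set to the interval $[-1,1]$.}
Let $m=\lceil\ell^{1/2}\rceil$. By Lemma \ref{lem:entropy}, the sum of $\cG_j$ over $x_0-m\le j<x_0$ is at most $C\ell$. By Lemma \ref{lem:rough}(a), $\E_j\cG_j\ge D_j/16$. So one of these levels, say $x_1$, has $\E_{x_0-1}D_{x_1}\le Cm$. Hence $D_{x_1}\le Cm$ with probability at least $1/2$.

Apply \eqref{eq:branch} from level $x_0-1$ to level $x_1$, choosing the signs so that the translates of $S$ stay in $[-1,1]$. This gives a translate $S'$ with $\int_{S'}u_{x_1}^-\le C_Wm$. By Lemma \ref{lem:rough}(b),
\[
Z_{x_1}\le C_Wm
\]
with probability at least $1/2$. Condition on $\cF_{x_1}$ and suppose that this holds.

\medskip\noindent\emph{Step 3: from integrals to pointwise bounds.}
Let $m'=4\lceil C_2\ell\rceil$, where the absolute constant $C_2$ is so large that $2^{-m'/4}\le\eta^{4p}$ and $0.97^{m'/2-1}\le\eta^3$. Note that $x_1-m'\ge x$.

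Let $\mathcal E_j\in\cF_j$ be the event that any $m$ consecutive terms of $|h_{j+1}|,\dots,|h_{x_1}|$ have sum at least $5$. By \eqref{eq:nu}, $\mathbb P(\mathcal E_{x_1-m'})\to1$ as $\eta\to0$. Let $x_1-m'\le j\le x_1-2m$. On $\mathcal E_j$, we apply Lemma \ref{lem:transport}, Lemma \ref{lem:entropy} and \eqref{eq:Theta} in turn, and obtain
\[
\bar Z_{x_1-m}\le C_Wm,\qquad Z_{j+m}\le CWm'+C_Wm,\qquad\Theta_j\le CWm'+C_Wm .
\]
Taking first $W$ and then $\eta$ small, the last term in Lemma \ref{lem:drift} is therefore at most $\eta^{-1}$ on $\mathcal E_j$. Iterating that lemma from level $x_1-2m$, and using \eqref{eq:crude}, gives
\[
\E_{x_1}\,\mathbf 1_{\mathcal E_j}\int U_j^p\,dE\le3\eta^{-1}\qquad\text{for }x_1-m'\le j\le x_1-m'/2 .
\]
So, with probability tending to $1$, we have $\int U_j^p\le\eta^{-2}$ for all these $j$. On this event we claim that
\begin{equation}\label{eq:active}
\psi_j(E)\ge\alpha\quad\Longrightarrow\quad r_j(E)\ge\theta\rho_j(E).
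\end{equation}
Suppose this fails at $E$. Since $\rho_j\le\psi_j+2$, we then have $U_j(E)\ge c/\theta$. By \eqref{eq:inside}, Cauchy's estimate and $M>\eta$, the functions $r_j$ and $g_j$ have Lipschitz constants at most $C\eta^{-4}$. Also $r_j(E)\ge c\eta^3$, and $\gamma$ is $\frac12$-H\"older continuous. Hence $U_j\ge c/\theta$ on an interval of length $\eta^8$. This gives $\int U_j^p\ge c\eta^{-12}$, a contradiction.

\medskip\noindent\emph{Step 4: the remaining energies.}
Put $e_j=(\theta\rho_j-r_j)_+$. By \eqref{eq:rho}, $e_j\le|g_j|^2\tilde e_j$. For the levels of Step 3, \eqref{eq:active} shows that $e_j$ vanishes unless $\psi_j<\alpha$. In that case $|E|>2+\alpha$ and $|g_j|\le0.98$. Hence $\sup e_j\le0.97\sup e_{j+1}$ for these levels.

Starting from $e_j\le1/\eta$, we arrive at $\sup e_{j+1}\le\eta^2$ for $j=x_1-m'$. At this level $e_j\le\eta^2|g_j|^2\le\eta\rho_j$, so $r_j\ge\theta\rho_j/2$ everywhere. This means that $M_j\le(1-\theta/2)M$, which proves \eqref{eq:block}.
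\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}\label{ss:weak}

By Proposition \ref{prop:moment} and \eqref{eq:conseq}, $\E\int\rho_x^2\,dE$ is bounded uniformly in $\eta$. By Fatou's lemma, almost surely each $\mu_x$ has a square integrable density. Part (i) now follows from Lemma \ref{lem:peel}.

For part (ii), let $I=\{E:|E|\le2+\alpha/2\}$ and $X_x(\eta)=\sup_{E\in I}1/\rho_x(E)$. By Harnack's inequality, $\rho_x$ changes by at most a factor $3$ over a distance $\eta/2$. So Proposition \ref{prop:moment} and \eqref{eq:conseq} give
\begin{equation}\label{eq:X}
\E X_x(\eta)^p\le C_W/\eta .
\end{equation}
We next show that, for all $R$ larger than an absolute constant and $z=E+i\eta$,
\begin{equation}\label{eq:occupation}
\sum_ve^{-2|v|/R}|G(v)|^2\le\frac C{1+E^2}+C\rho_0(E)\sum_{j\ge0}e^{-2j/R}X_{j+1}(\eta).
\end{equation}
By \eqref{eq:rec}, \eqref{eq:rho} and induction on $j$, we have the current inequality
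\[
\sum_{|v|=j}|G(v)|^2\big(\eta+\tilde\rho_j(E-\sV(v))\big)\le\rho_0(E).
\]
Call $v$ \emph{allowed} if $|E-\sV(v)|\le2+\alpha/4$. For such $v$ with $|v|=j$, we have $\tilde\rho_j(E-\sV(v))\ge1/X_{j+1}$. So the allowed vertices contribute at most the last term of \eqref{eq:occupation}.

Let $\varphi(v)=e^{-|v|/R}G(v)$, and let $\varphi'$ be its restriction to the other vertices. The equation $(\sT+\sV-z)G=\delta_o$ gives
\[
\|\varphi'\|\le\frac{2e^{1/R}}{2+\alpha/4}\,\|\varphi\|+\frac{\mathbf 1\{|E|>2\}}{|E|}.
\]
For large $R$ the first coefficient is at most $1-c$, and \eqref{eq:occupation} follows.

Now combine \eqref{eq:derivative} with \eqref{eq:occupation} for $R=K$. For $E\in I$ this gives
\[
\Big|\frac{\partial}{\partial\eta}\frac1{\rho_0}\Big|\le\frac{|g_0'|}{\rho_0^2}\le CX_0^2+CX_0\sum_{j\ge0}e^{-2j/K}X_{j+1}+X_0M_0 .
\]
By \eqref{eq:X} and Proposition \ref{prop:memory}, the right side has expectation at most $C_WK\eta^{-2/p}\le C_W\eta^{-1/2}$. This is integrable at $\eta=0$. Therefore
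\[
X_x^*:=\sup_{0<\eta\le\eta_0}X_x(\eta)\qquad\text{satisfies}\qquad\E X^*_x<\infty .
\]

Finally, integrate \eqref{eq:occupation} over $E$, apply Plancherel's theorem and let $\eta\to0$. We obtain
\[
\int_0^\infty P_t(R)\,dt\le C+C\sum_{j\ge0}e^{-2j/R}X^*_{j+1}.
\]
The sequence $(X_j^*)$ is stationary and ergodic. After division by $R$, the right side converges to $\frac12C\,\E X_0^*$, both almost surely and in expectation. This proves \eqref{eq:ballistic}. \qed

\subsection{Strong disorder}\label{ss:strong}

Let $\sH^{(n)}$ be the restriction of $\sH$ to the words of length at most $n$. We start with a fractional moment estimate in the spirit of \cite{AM}.

\begin{lemma}\label{lem:loc}
If $W$ is large enough, then for all $n$ and all $v$ with $1\le|v|\le n$,
\[
\E\sup_t|\langle\delta_v,e^{-it\sH^{(n)}}\delta_o\rangle|\le3\cdot8^{-|v|}.
\]
\end{lemma}

\begin{proof}
In this proof $g_j$ and $\mu_0$ refer to the finite tree, and energies are real. Let $k=|v|$. Given $E_1$, put $E_{j+1}=E_j-v_{j+1}h_{j+1}$ and $a(E_1)=\prod_{j=1}^k|g_j(E_j)|$. The function $a$ does not depend on $h_1$.

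Fix $h_{k+1},\dots,h_n$, and use $E_1,\dots,E_k$ as variables in place of $E_1,h_2,\dots,h_k$. Then $g_j(E_j)$ does not depend on $E_1,\dots,E_{j-1}$. For $j<k$,
\[
g_j(E_j)=-\big(E_j+\tfrac12g_{j+1}(E_{j+1})+\tfrac12g_{j+1}(2E_j-E_{j+1})\big)^{-1}.
\]
As a function of $E_j$, this is the Stieltjes transform of a probability measure. By \eqref{eq:weak}, the integral of $|g_j|^{1/2}$ over $|E_j-E_{j+1}|\le W$ is at most $C\sqrt W$. Integrating in the order $E_1,\dots,E_k$ gives
\[
\E\int_{|E_1|\le8^k+W}a(E_1)^{1/2}\,dE_1\le C^kW^{1-k/2}.
\]
Let $\mathcal B$ be the set of $E_1$ with $|E_1|\le8^k+W$ for which $a(E_1)>8^{-k}$, together with the eigenvalues of the finite tree operator $\sH_1$. Then $\E|\mathcal B|\le C^kW^{1-k/2}$.

We use the spectral averaging bound \cite{CH}: if $T$ and $F$ are Hermitian matrices with $F\ge|\varphi\rangle\langle\varphi|$, then $\int\langle\varphi,\mathbf 1_{\mathcal B}(T+sF)\varphi\rangle\,ds\le C|\mathcal B|$. The operator $\sH^{(n)}-v_1h_1$ has this form, with $s=-v_1h_1$ and $\varphi=\delta_o$. Here $F$ equals $1$ at the root, $0$ on the subtree of $v_1$, and $2$ on the other subtree. Hence $\E\mu_0(v_1h_1+\mathcal B)\le(C/\sqrt W)^k$. Also $\mu_0(|E|>8^k)\le64^{-k}$, since $\mu_0$ has second moment $1$.

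For large $W$, the union of these two sets of energies has expected $\mu_0$-measure at most $2\cdot64^{-k}$. By the Cauchy-Schwarz inequality, the eigenvalues in it contribute at most $\sqrt2\cdot8^{-k}$ to the expectation in the lemma. For any other eigenvalue $E$, with eigenprojection $\Pi_E$, we solve the eigenvalue equation on the subtree of $v_1$ and find
\[
|\langle\delta_v,\Pi_E\delta_o\rangle|\le a(E-v_1h_1)\,\mu_0(\{E\})\le8^{-k}\mu_0(\{E\}).
\]
Summing over $E$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
By strong resolvent convergence and Fatou's lemma, Lemma \ref{lem:loc} holds for $\sH$ as well. Summing over $|v|>R$ gives the bound in (ii). By the RAGE theorem \cite{AWbook}, each $\mu_x$ is almost surely pure point. Lemma \ref{lem:peel} completes the proof of (ii).

For (i), let $\|A\|=\|B\|=1$. By symmetry assume that $a=\max S_A<\min S_B=a+d$. Removing $\Phi_x+\Phi_{x+1}$ from $H_L$ decouples the sites $\le x$ from the sites $>x$. By Duhamel's formula the commutator is therefore bounded by $8|t|$. So we may assume that $q=\lfloor d/8\rfloor\ge3$.

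The projection $F_x=(1-Q_x)Q_{x+1}$ commutes with every term of $H_L$, and it annihilates $\Phi_x$ and $\Phi_{x+1}$. If $a<x<a+d-1$, it also commutes with $A$ and $B$, and $[\tau^L_t(A),B]$ vanishes on its range. We may thus restrict all operators to the common kernel of these projections. There $Q_x$ is non-increasing in $x$ for $a<x<a+d$.

Put $x_j=a+jq$. Let $x=x_j$ and $x'=x_{j+1}$ with $2\le j\le5$. Let $H'$ be obtained from $H_L$ by deleting some terms $\Phi_y$ with $y\notin[x,x']$. We claim that
\begin{equation}\label{eq:cross}
\|Q_{x'}e^{-isH'}(1-Q_x)\|\le s^2\epsilon_j,\qquad\E\epsilon_j\le3\cdot4^{1-q},
\end{equation}
with $\epsilon_j$ independent of $s$. To see this, note that $H'-\Phi_{x'}$ conserves $Q_{x'}$, and that $H''=H'-\Phi_{x'}-\Phi_x$ also conserves $Q_x$. Moreover $\Phi_{x'}=\Phi_{x'}Q_{x'-1}$ and $\Phi_x=(1-Q_{x+1})\Phi_x$. Two applications of Duhamel's formula bound the norm in \eqref{eq:cross} by
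\[
s^2\sup_{s'}\|Q_{x'-1}e^{-is'H''}Q_x(1-Q_{x+1})\|.
\]
When $Q_x=1$ and $Q_{x'}=0$, the sites strictly between $x$ and $x'$ are decoupled from the rest under $H''$. They evolve as a tree of depth $q-1$. The supremum is thus the largest amplitude of a transition from the root to the set of leaves, and \eqref{eq:cross} follows from Lemma \ref{lem:loc}.

Let $\epsilon=\epsilon_2+\dots+\epsilon_5$. Consider the following two choices, for $i=0,1,2$:
\[
\Pi_i=1-Q_{x_{4+i}},\quad\Gamma=\Phi_{x_6+1}+\Phi_{x_6+2};\qquad\qquad\Pi_i=Q_{x_{4-i}},\quad\Gamma=\Phi_{x_2-2}+\Phi_{x_2-1}.
\]
In both cases the $\Pi_i$ commute with $A$ and $B$, and $\Gamma\Pi_2=0$. Also $H'=H_L-\Gamma$ decouples $S_A$ from $S_B$. By \eqref{eq:cross} and its adjoint, $\|(1-\Pi_{i+1})e^{-isH'}\Pi_i\|\le s^2\epsilon$ for $i=0,1$. Duhamel's formula then gives $\|(e^{\pm itH_L}-e^{\pm itH'})\Pi_1\|\le2|t|^3\epsilon$. Since $\Pi_0\le\Pi_1$ and $\|e^{itH_L}-e^{itH'}\|\le2|t|$, we obtain
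\[
\big\|\big(\tau_t^L(A)-e^{itH'}Ae^{-itH'}\big)\Pi_0\big\|\le6|t|^3\epsilon .
\]
The two choices of $\Pi_0$ add up to the identity. Hence
\[
\|[\tau^L_t(A),B]\|\le\min(2,24|t|^3\epsilon)\le C|t|\epsilon^{1/3}.
\]
Taking expectations proves (i). The constants do not depend on $L$, so the bound passes to $\tau_t$.
\end{proof}

\section{Appendix: a sum rule}

The following inequality is a form of the step-by-step sum rule of \cite{KS}. We give a direct proof.

\begin{lemma}\label{lem:sumrule}
Let $g$ be the Stieltjes transform of an even probability measure with second moment $1$, and let $w(E)=(2\pi)^{-1}\sqrt{(4-E^2)_+}$. For $|Y|\le1$ and $0<\eta\le1$,
\[
\int w(E-Y)\log|g(E+i\eta)|^2\,dE\ge-\tfrac12Y^2-C\sqrt\eta .
\]
\end{lemma}

\begin{proof}
The function $\xi(t)=\pi^{-1}\arg g(t+i0)-\mathbf 1\{t>0\}$ is odd, and it satisfies $|\xi|\le1$ and $t\xi(t)\le0$. We have $-zg(z)=1+z^{-2}+o(z^{-2})$ as $z\to i\infty$. The exponential representation of Herglotz functions and monotone convergence therefore give
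\[
\log(-zg(z))=\int\frac{\xi(t)}{t-z}\,dt,\qquad\int t\,\xi(t)\,dt=-1 .
\]
In particular $\int|\xi|\le3$ and $\int\xi=0$. With $m(\zeta)=\int w(E)(\zeta-E)^{-1}dE$, it follows that
\[
\int w(E-Y)\log|g(E+i\eta)|\,dE=\int\xi(t)\re m(t-Y-i\eta)\,dt-\int w(E-Y)\log|E+i\eta|\,dE .
\]
The function $m$ is bounded and $\frac12$-H\"older continuous up to the real axis. So setting $\eta=0$ on the right changes it by at most $C\sqrt\eta$. For real $s$ and $|Y|\le2$,
\[
\re m(s)=\tfrac12s-\tfrac12\sgn(s)\sqrt{(s^2-4)_+},\qquad\int w(E-Y)\log|E|\,dE=\tfrac14Y^2-\tfrac12 .
\]
The linear part of $\re m$ contributes $-1/2$. The square root contributes a non-negative amount, because $t$ and $t-Y$ have the same sign when $|t-Y|>2$. The total is at least $-Y^2/4$, and the lemma follows on multiplying by $2$.
\end{proof}

\end{document}
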